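# Novikov's exponential growth conjecture: counterexamples and the critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Novikov conjectured that the incidence coefficients of the Morse complex of a closed 1-form grow at most exponentially, at least for generic or real-analytic data. We disprove both versions. In every nonzero class in $H^1(M;\mathbb R)$, on every closed manifold $M$ of dimension at least 4, there are a Morse form and an open set of metrics in which a Baire-generic metric has arbitrarily fast growth. There are real-analytic counterexamples in every dimension at least 6. The zeta function of the flow can have radius of convergence zero. In the positive direction, the conjecture holds for every smooth transverse gradient in dimension at most 3. It also holds for a dense set of $C^r$ metrics, for each finite $r$ and in every dimension.

## 1. Introduction

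Let $\omega$ be a Morse form, that is, a closed 1-form with nondegenerate zeros, on a closed connected $n$-manifold $M$. A metric $g$ defines the flow of $v=-\operatorname{grad}_g\omega$. The index of a zero $p$ is $\dim W^u(p)$. A *connection* is a nonconstant trajectory $\gamma$ from a zero to a zero, and its *action* is $-\int_\gamma\omega>0$.

Call $g$ *transverse* if all stable and unstable manifolds of zeros meet transversally. Connections that lower the index by one are then called *instantons*. They carry signs, and only finitely many have action below a given bound. Let $n_\lambda(p,q)$ be the signed number of instantons from $p$ to $q$ with action $\lambda$. The series $\sum_\lambda n_\lambda(p,q)t^\lambda$ are the entries of the boundary operator of the Novikov complex.

Novikov conjectured that these coefficients grow at most exponentially, so that the series converge near $t=0$. The conjecture has been stated in three forms (see [P2] and [P3, §1.1]):

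- for every transverse gradient;
- for generic gradients, where Arnold's formulation [Ar] asks for the same bound on the unsigned count;
- for real-analytic data [N].

Burghelea and Haller [BH2] added the corresponding conjecture for closed orbits.

**Previous results.** Pajitnov proved that the series are rational for a $C^0$-open and $C^0$-dense set of transverse gradients [P1, P2, P3]. Schütz's formula relating closed orbits to torsion [S] concerns gradients of this kind. Pajitnov also bounded the unsigned count for a $C^0$-dense set of gradients [P2], and gave examples with arbitrarily small positive radius of convergence [P4]. Burghelea and Haller [BH1] deduced the conjecture from a volume growth condition, which they proved to be $C^0$-dense. I know of no earlier counterexample, and of no general density result in a topology finer than $C^0$.

**New results.** Let $\mathrm{Met}^r$ be the space of $C^r$ metrics. Throughout, $\Psi:(0,\infty)\to[1,\infty)$ is an arbitrary function, for example $e^{\lambda^2}$. Consider the property

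$$\sup_\lambda\ |n_\lambda(p,q)|/\Psi(\lambda)=\infty. \tag{$*$}$$

**Theorem A.** *Let $n\ge4$ and $0\ne\xi\in H^1(M;\mathbb R)$. There are a Morse form $\omega\in\xi$, zeros $p,q$ of indices $2,1$, and a nonempty $C^1$-open set $\mathcal U$ of metrics with the following property. For every $\Psi$ and every $1\le r\le\infty$, the transverse metrics satisfying $(*)$ are residual in $\mathcal U\cap\mathrm{Met}^r$.*

The proof also works among metrics that are standard on fixed small Morse charts at the zeros. In particular, Pajitnov's open set need not be $C^1$-dense.

**Corollary B.** *Suppose that $n\geq 4$ and $M$ fibres over the circle. There is a Morse function $M\to S^1$ with exactly two critical points such that, for a generic metric in a nonempty open subset of $\mathrm{Met}^\infty$, the Lefschetz zeta function of the gradient flow has radius of convergence zero.*

**Theorem C.** *For every $\Psi$ there are a real-analytic Morse function $T^2\times S^2\times S^2\to S^1$ and a transverse real-analytic metric satisfying $(*)$ for some pair of critical points. Such examples exist in every dimension $n\ge6$.*

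**Theorem D.** *Let $n\le3$, let $\omega$ be any Morse form, and let $g$ be any smooth transverse metric. There is $C$ such that, for every zero $\tilde p$ in the universal cover,*

$$\sum_{\tilde q}|n(\tilde p,\tilde q)|\le Ce^{C\lambda}.$$

*Here $n(\tilde p,\tilde q)$ is the signed number of instantons, and the sum is over the zeros $\tilde q$ reached by instantons of action at most $\lambda$.*

**Theorem E.** *Let $\omega$ be any Morse form, in any dimension, and let $1\le r<\infty$. For a dense set of $g\in\mathrm{Met}^r$, the metric is transverse and the total number of instantons of action at most $\lambda$ is at most $Ce^{C\lambda}$, for some $C=C(g)$.*

Thus the conjecture for signed counts, in both its unrestricted and its Baire-generic form, holds exactly in dimensions at most 3. In $\mathcal U\cap \mathrm{Met}^r$ with $r$ finite, exponential growth is dense but meagre. I do not decide the analytic case in dimensions 4 and 5, the case $r=\infty$ of Theorem E, or measure-theoretic versions of genericity.

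**Sources of ideas.** Theorem A uses a blender in the sense of Bonatti and Díaz [BD], and an induction on the order of tangency modelled on Gonchenko, Shilnikov and Turaev [GST]. Kaloshin [Ka] used such tangencies to create many periodic points. Tangencies between manifolds of complementary dimension create intersections whose signs cancel. We instead make $W^u(p)$ wind many times around $W^s(p)$, which creates instantons of a single sign. The effect of one homoclinic bifurcation is studied in [H, LM]. Theorem C is inspired by Kozlovskii's analytic example of fast growth of unsigned intersections [Ko]. Theorem E builds on the algebraic approximation method of Artin and Mazur [AM].

## 2. Standard tools

We freely use the stable manifold theorem, the inclination lemma in $C^r$, and the Kupka–Smale theorem; see [PM]. We also use three standard facts.

**(T1) Fields and metrics.** A field $v'$ that equals $v$ near the zeros and satisfies $\omega(v')<0$ elsewhere is a negative gradient of $\omega$ [S, Lemma 2.3]. For small changes there is an explicit formula. If $G=g^{-1}$ and $u=G\omega$, then

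$$G'=G+\frac{w\otimes u+u\otimes w}{\omega(u)}-\frac{\omega(w)\,u\otimes u}{\omega(u)^2} \tag{1}$$

satisfies $G'\omega=u+w$. Consequently, a compactly supported diffeomorphism of a cross-section that is $C^{r+1}$-close to the identity can be inserted into the flow by a local $C^r$-small change of $g$. The Kupka–Smale theorem likewise holds in the space of metrics.

**(T2) Compactness.** If $g_i\to g$ in $C^1$, connections of $g_i$ with bounded action subconverge to a possibly broken connection of $g$, and the actions converge. If all connections of action at most $\lambda$ are transverse, the same holds for $C^1$-nearby metrics. The instantons in this range then correspond bijectively, with the same signs and actions.

**(T3) Rational approximation.** Given $(\omega,g)$ with $[\omega]\neq0$, there is a Morse function $f:M\to\mathbb R/\mathbb Z$, with the same critical points and with distinct critical values, such that $df(v)/\omega(v)$ lies between two positive constants off the zeros. To obtain it, add to $\omega$ a small closed form vanishing near the zeros and rescale [S, §4.2]. A connection of action $\lambda$ therefore crosses at most $C\lambda+C$ critical levels of $f$.

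## 3. Generic counterexamples

### 3.1 The open set

Put $m=n-1\ge3$. Choose an embedded loop with trivial normal bundle on which $\xi$ is positive. Choose a Morse representative of $\xi$ that is a constant multiple of $d\tau$ on a tube $S^1_\tau\times D$ around the loop, where $D$ is an open $m$-ball. Start with $v=-\partial_\tau$ on the tube.

In a flow box over a small ball $E\subset D$, insert a standard cancelling pair of zeros $p,q$ of indices $2,1$. They are joined inside the box by one transverse instanton $\sigma$, of action $\lambda_1$. This defines $\omega$. Just below the box, insert into the flow a diffeomorphism $h$ of $D$ that is isotopic to the identity with compact support.

Let $\Phi$ be the partially defined return map of a section $D$ just above the box. It equals $h$ outside $E$. The section contains an $(m-2)$-sphere $B\subset E$ of $W^s(p)$ and an arc $A\subset h(E)$ of $W^u(p)$. We arrange the following properties.

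**(i)** $\Phi$ has hyperbolic fixed points $P,Q$. The eigenvalues at $P$ are a real $\kappa>1$, a nonreal pair $\nu,\bar\nu$ with $|\nu|<1$, and $m-3$ eigenvalues of modulus less than $|\nu|$. Those at $Q$ are a nonreal pair $\mu,\bar\mu$ with $|\mu|>1$, and $m-2$ eigenvalues of modulus less than 1.

**(ii)** $P$ has a transverse homoclinic orbit. Each of the pairs $(W^u(Q),W^s(P))$, $(A,W^s(P))$ and $(W^u(Q),B)$ has a transverse intersection. We fix one orbit of each kind.

**(iii)** In a chart $(y_1,y_2,x)\in\mathbb R^2\times\mathbb R^{m-2}$ away from $P,Q$, we have
$$\Phi(y_1,y_2,x)=\Big(8y_1\mp4,\ \frac{4y_2\mp2}{3},\ \frac x8\pm\frac e2\Big)$$
on the boxes $R_\pm=\{|y_1\mp\tfrac12|\le\tfrac14,\ |y_2|\le2,\ |x|\le1\}$. Here $e$ is a fixed unit vector.

**(iv)** $W^u(P)$ contains the segment $\gamma^*=\{|y_1|\le2,\ y_2=0,\ x=0\}$, and $W^s(Q)$ contains the disc $\Delta=\{y=0,\ |x|\le2\}$. The closure of
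$$V=\{|y_1|<\tfrac32,\ |y_2|<\tfrac14,\ |x|<\tfrac14\}$$
misses $\Phi(R_\pm)$, the orbits in (ii), the strictly backward iterates of $\gamma^*$, and the strictly forward iterates of $\Delta$.

**(v)** The only connection from $p$ with action at most $\lambda_1$ is $\sigma$.

To construct $h$, prescribe linear maps near $P,Q$ and the maps in (iii), in separate regions away from $E$. For each required intersection or inclusion, prescribe one more embedding of a ball. It maps a thin neighbourhood of a point, arc or disc leaving one region to a thin neighbourhood of the corresponding object entering the next. We obtain finitely many orientation-preserving embeddings of disjoint balls with disjoint images. The disc theorem extends them to the required $h$. Property (v) holds because a trajectory from $p$ cannot leave the flow box before its action exceeds $\lambda_1$.

Let $\mathcal U$ be a small $C^1$-neighbourhood of a metric realizing this flow. All the objects above have continuations in $\mathcal U$. The properties persist, with the formulas in (iii) and (iv) holding up to $C^1$-small errors.

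Until §3.5 all metrics are smooth. A *perturbation supported in $U\subset D$* replaces $\Phi$ by $\psi\circ\Phi$, where the diffeomorphism $\psi$ is supported in $U$.

### 3.2 Many orbits from $P$ to $Q$

**Lemma 1.** *For $g\in\mathcal U$ and any $L$, an arbitrarily $C^\infty$-small perturbation supported in $V$ produces $L$ distinct orbits from $P$ to $Q$.*

*Proof.* Call an arc *admissible* if it is a graph over $y_1\in[-1,1]$ with $|y_2|<1$, $|x|<1$ and slope less than $1/100$. The disc $\Delta$ is a graph $y=d(x)$, with $d$ small in $C^1$. An admissible arc has exactly one point where $y_1=d_1(x)$. If the arc misses $\Delta$, it passes *above* or *below* $\Delta$ according to the sign of $y_2-d_2(x)$ at that point.

If the arc passes above, then $y_2>-1/50$ along it. By (iii), the image of its part in $R_+$ contains a unique admissible arc. If it passes below, the same holds with $R_-$. We can iterate this procedure until an arc meets $\Delta$.

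Let $\gamma$ be admissible, and let $\gamma_t$ be its translate by $t$ in the $y_2$-direction. We claim that the procedure stops for arbitrarily small values of $t$. Otherwise it never stops for $t$ in some interval $[0,t_0]$. By connectedness, the sequence of boxes is then independent of $t$. Thus there are points $z\in\gamma_0$ and $z'\in\gamma_{t_0}$ whose iterates always lie in the same box.

Their difference is nonzero and satisfies $|\delta x|\le|\delta y|$. On each convex box, $\Phi$ preserves this inequality and multiplies $|\delta y|$ by at least $5/4$. This contradicts boundedness and proves the claim.

By the homoclinic orbit and the inclination lemma, $W^u(P)$ contains $L$ disjoint admissible arcs near $\gamma^*$ whose strictly backward iterates miss $V$. Translate each by a small amount supplied by the claim, using disjoint supports in $V$. The resulting orbits stay in $\Phi(R_+)\cup\Phi(R_-)$ until they reach $\Delta$, and then converge to $Q$. Each visits $V$ exactly once. So they are orbits of the perturbed map, and they are distinct. ∎

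### 3.3 Contact of arbitrary order

Consider an orbit from $P$ to $Q$. At a point of it, parametrize $W^u(P)$ by a regular curve $c(s)$. Define $W^s(Q)$ locally by $\pi=0$, where $\pi$ is a submersion to $\mathbb R^2$. The orbit has *order at least $r$* if $\pi(c(s))=O(s^{r+1})$. Every such orbit has order at least 0.

After a small perturbation, the eigenvalues at $P,Q$ are nonresonant, and $\arg\mu$ and $\arg\nu$ are irrational multiples of $\pi$. By Sternberg's theorem [St], a nonresonant hyperbolic fixed point is smoothly linearizable. So there are charts in which

$$\Phi(y,x)=(\mu y,Sx)\quad\text{near }Q,\qquad \Phi(u,\zeta,\eta)=(\kappa u,\nu\zeta,T\eta)\quad\text{near }P,$$

with $y,\zeta\in\mathbb C$, $u\in\mathbb R$, $\|S\|<1$ and $\|T\|<|\nu|$.

Let $z_*\in W^s_{\rm loc}(P)$ lie on the chosen orbit from $Q$ to $P$. Near $z_*$, the surface $W^u(Q)$ has a parametrization
$$(u,t)\mapsto(u,\zeta(u,t),\eta(u,t)).$$
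After another small perturbation, $\partial_t\zeta(0,0)\ne0$. We assume these normalizations.

**Lemma 2.** *Suppose that finitely many distinct orbits from $P$ to $Q$ are given, and that two of them have order at least $r$. An arbitrarily $C^\infty$-small perturbation replaces these two by one orbit of order at least $r+1$, distinct from the others. It preserves the normalizations and the germs of $\Phi$ along the other given orbits and the orbits in (ii).*

*Proof.* Choose $z_1\in W^s_{\rm loc}(Q)$ on the first orbit and $z_2=(u_0,0,0)\in W^u_{\rm loc}(P)$ on the second. The orbits concerned accumulate only at $P$ and $Q$. We may therefore choose small disjoint balls $U_i\ni z_i$ containing no other point of their closures. All perturbations will be supported in $U_1\cup U_2$. In this proof, "jet" means the $(r+1)$-jet at 0 of a parametrized curve.

*Step 1. Every jet in $W^u_{\rm loc}(Q)$ is a limit of jets in $W^u(P)$, under perturbations in $U_1$ tending to zero.*

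Write $W^u(P)$ at $z_1$ as $(y(s),x(s))$, where $y(s)=bs^{r+1}+O(s^{r+2})$. If $b=0$ the lemma is already proved, so assume $b\neq0$. Let the target jet be $(\sum_{j\le r+1}Y_j\theta^j,0)$. By density, we may assume $Y_{r+1}\ne0$.

Let $k\to\infty$ along a sequence for which $\arg(b\mu^k)\to\arg Y_{r+1}$. Define $\varepsilon_k>0$ and a polynomial $p_k$ by
$$\varepsilon_k^{r+1}|b\mu^k|=|Y_{r+1}|,\qquad p_k(s)=\mu^{-k}\sum_{j=0}^rY_j(s/\varepsilon_k)^j.$$
The $j$th coefficient of $p_k$ is $O(|\mu|^{-k(1-j/(r+1))})$, which tends to zero. So a perturbation in $U_1$, tending to zero in $C^\infty$, replaces $y(s)$ by $y(s)+p_k(s)$ near $s=0$.

Put $s=\varepsilon_k\theta$ and apply $\Phi^k$. The resulting jet is
$$\Big(\sum_{j=0}^rY_j\theta^j+b\mu^k\varepsilon_k^{r+1}\theta^{r+1},\ \ S^kx(\varepsilon_k\theta)\Big),$$
and it converges to the target. By applying a fixed further iterate, we get the same conclusion for jets in $W^u(Q)$ near $z_*$.

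*Step 2. For every $w\in\mathbb C$, the jet $J_w=(u_0+\theta,w\theta^{r+1},0)$ is a limit of jets in $W^u(Q)$.*

In the parametrization of $W^u(Q)$ near $z_*$, take the curve
$$u=\kappa^{-l}(u_0+\theta),\qquad t=c|\nu|^{-l}\theta^{r+1},$$
where $c\ge0$. The jet of its image under $\Phi^l$ is
$$\big(u_0+\theta,\ c(\nu/|\nu|)^l\,\partial_t\zeta(0,0)\,\theta^{r+1},\ 0\big)+o(1).$$
A suitable $c$ and a suitable sequence $l\to\infty$ give $J_w$.

Now choose first $l$ and then $k$ large. Steps 1 and 2 approximate $J_w$ by a jet of $W^u(P)$, using an arbitrarily small perturbation in $U_1$. The orbit carrying this jet passes successively near $z_1,Q,z_*,P,z_2$. It does not meet $U_1\cup U_2$ in between.

*Step 3. Cancellation.*

Let $\pi$ define $W^s(Q)$ at $z_2$. Since $D\pi$ is onto, it is invertible on a generic 2-plane near the $\zeta$-plane. Choose a small perturbation $\psi_0$ in $U_2$ that fixes the $u$-axis pointwise and makes $\partial_\zeta(\pi\psi_0)(z_2)$ invertible.

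The second orbit has order at least $r$. Hence, as jets,
$$\pi\psi_0J_w=\big(b'+\partial_\zeta(\pi\psi_0)(z_2)\,w\big)\theta^{r+1}$$
for some $b'\in\mathbb R^2$. Choose $w$ to make this zero.

Since $J_w$ is immersive, a jet close to $J_w$ is carried exactly to $J_w$ by a $C^\infty$-small diffeomorphism $\psi_1$ supported in $U_2$. Apply this to the jet of $W^u(P)$ constructed above, and perturb in $U_2$ by $\psi_0\psi_1$. The resulting orbit has order at least $r+1$. It meets $U_1$, so it differs from the other given orbits. ∎

A *ribbon* is an arc in the section that lies both in a forward iterate of $A$ and in a backward iterate of $B$. It gives a one-parameter family of connections from $p$ to $p$.

**Proposition 3.** *Metrics with a ribbon are dense in $\mathcal U\cap\mathrm{Met}^\infty$.*

*Proof.* Fix $r\ge1$. Make the normalizations above, and use Lemma 1 to create $2^r$ orbits from $P$ to $Q$. Repeated use of Lemma 2 gives an orbit of order at least $r$.

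In a small ball $U$ around a point of this orbit, choose coordinates $(s,x,y)\in\mathbb R\times\mathbb R^{m-3}\times\mathbb C$ such that
$$W^s(Q)=\{y=0\},\qquad W^u(P)=\{(s,0,y(s))\},\qquad y(s)=O(s^{r+1}).$$
For a cutoff $\chi$ equal to 1 near 0, the function $\chi(s/\delta)y(s)$ has $C^r$-norm $O(\delta)$. Subtracting it moves a subarc of $W^u(P)$ into $W^s(Q)$.

By (ii) and the inclination lemma, pieces of forward iterates of $A$ converge in $C^r$ to this piece of $W^u(P)$. Likewise, pieces of backward iterates of $B$ converge to this piece of $W^s(Q)$. Their orbits back to $A$ and forward to $B$ do not return to $U$. Composing the preceding move with two more $C^r$-small diffeomorphisms in $U$ therefore produces a ribbon. All perturbations are smooth and $r$ was arbitrary, so (T1) finishes the proof. ∎

### 3.4 Ribbons produce large coefficients

**Lemma 4.** *Suppose that $g\in\mathcal U$ has a ribbon. There is $\lambda$ such that, for every $N$, every $C^\infty$-neighbourhood of $g$ contains transverse metrics $g_0,g_1$ with*
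$$n_\lambda(p,q;g_1)-n_\lambda(p,q;g_0)=\pm N.$$

*Proof.* Let $\gamma$ be the trajectory through an interior point $z$ of the ribbon. Let $\lambda_0$ be its action, and put $\lambda=\lambda_0+\lambda_1$.

Take a small ball $\Sigma$ around $z$ in the section, with coordinates $(s,x,y)\in\mathbb R\times\mathbb R^{m-3}\times\mathbb C$. Choose them so that the piece of $W^s(p)$ following $\gamma$ is $B'=\{y=0\}$, and the piece of $W^u(p)$ arriving along $\gamma$ is the $s$-axis.

In a level of the flow box between $p$ and $q$, the circle of $W^u(p)$ meets the sphere of $W^s(q)$ once, transversally. The circle therefore has a tubular neighbourhood $S^1\times D^{m-1}$ in which that sphere is $\{1\}\times D^{m-1}$. If $\Sigma$ is small, the flow past $p$ carries $\Sigma\setminus B'$ into this neighbourhood. Its first coordinate is a submersion
$$\vartheta:\Sigma\setminus B'\to S^1.$$

This map has degree $\pm1$ on a meridian of $B'$. Indeed, in a chart at $p$, a loop keeps its linking number with the local stable manifold as it flows. Thus the cooriented hypersurface $H=\vartheta^{-1}(1)$ has intersection number $\pm N$ with any loop on which $y$ has winding number $N$. The points of $H$ are those that pass $p$ and then follow $\sigma$ to $q$. This description persists under small changes of metric.

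By (v), the only broken connection from $p$ to $q$ that passes through $z$ and has action $\lambda$ is $\gamma$ followed by $\sigma$. By (T2), there is a small neighbourhood $K\subset M$ of $z$ with the following property. For all metrics near $g$, every connection from $p$ to $q$ that has action $\lambda$ and meets $K$ closely follows $\gamma$ and $\sigma$. It therefore corresponds to an intersection of the arriving arc with $H$.

Choose a cutoff $\chi(s)$ with very small support, equal to 1 near 0. Choose a smooth step function $\beta(s)$ that rises from 0 to 1 within the interior of $\{\chi=1\}$. By changes inside $K$, just before $\Sigma$, move the arriving arc to
$$A_0:\ y=\varepsilon\chi(s),\qquad\text{or to}\qquad A_1:\ y=\varepsilon\chi(s)e^{2\pi iN\beta(s)}.$$
Both metrics tend to $g$ in $C^\infty$ as $\varepsilon\to0$. We can make them differ from each other only over a compact $s$-interval in the interior of $\{\chi=1\}$. The difference $A_1-A_0$ is then a loop in $\Sigma\setminus B'$ with winding number $N$.

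Add the same, much smaller, generic tensor to both metrics, so that both become transverse. The winding number is unchanged. Instantons that avoid the set where the metrics differ are common to both and have the same signs. The difference of the two signed counts is therefore $(A_1-A_0)\cdot H=\pm N$. ∎

### 3.5 Proofs of Theorem A and Corollary B

In Lemma 4, the action $\lambda$ is fixed before $N$ is chosen. Hence, for each $j$, the smooth transverse metrics with $|n_\lambda(p,q)|>j\Psi(\lambda)$ for some $\lambda$ are dense in $\mathcal U\cap\mathrm{Met}^r$. By (T2), each such inequality persists on a $C^1$-neighbourhood. Intersecting these open dense sets with the residual set of transverse metrics proves Theorem A. ∎

For Corollary B, start the construction from a fibration over $\mathbb R/\mathbb Z$ with connected fibres. Then $p,q$ are the only critical points, and the Novikov differential is multiplication by
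$$\mathcal N(t)=\sum_{k\ge0}n_{\lambda_1+k}(p,q)t^k=\pm1+\cdots.$$
For a generic metric all closed orbits are nondegenerate, and the zeta function is
$$\zeta(t)=\exp\sum_\gamma\frac{\epsilon(\gamma)}{m(\gamma)}\,t^{-\int_\gamma\omega}.$$
Here $\gamma$ runs over the closed orbits, $\epsilon(\gamma)$ is the Lefschetz sign, and $m(\gamma)$ is the multiplicity.

The Hutchings–Lee formula [H, Theorem B] says that $\zeta$ times the torsion of the Novikov complex equals the Reidemeister torsion of the infinite cyclic cover, up to $\pm t^k$. The latter torsion is a rational function, and the former is $\mathcal N^{\pm1}$. If $\zeta$ had positive radius of convergence, so would $\mathcal N$. Theorem A with $\Psi(\lambda)=e^{\lambda^2}$ excludes this generically. ∎

## 4. Analytic counterexamples

Cutoff functions are no longer available. We use a circle symmetry to make the existence of a ribbon a finite-dimensional linear condition.

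### 4.1 The base flow

Let $X=T^2\times S^2$, with coordinates $(\tau,x)\in(\mathbb R/\mathbb Z)^2$ and $(w,h)\in\mathbb C\times\mathbb R$, where $|w|^2+h^2=1$. Write $w=|w|e^{2\pi i\theta}$, and let $R_\beta$ add $\beta$ to $\theta$. This circle action fixes the tori $X_\pm=\{h=\pm1\}$. Its quotient is $Y=T^2\times[-1,1]$.

**Lemma 5.** *There are an invariant analytic Morse function $f:X\to\mathbb R/\mathbb Z$ and an invariant analytic field $v$ with the following properties.*

1. *Off the critical points, $df(v)<0$. At each critical point, $v$ has the 1-jet of a negative gradient of $f$.*
2. *The critical points are $p_4,p_3\in X_+$ and $p_1,p_0\in X_-$, where $p_i$ has index $i$. The field is transverse. Exactly one connection leaves $p_1$, and it ends at $p_0$.*
3. *The quotient flow in the interior of $Y$ has hyperbolic saddle periodic orbits $O_+,O_-$ and transverse connecting orbits*
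$$\gamma_0:p_3\to O_+,\quad\delta:O_+\to O_-,\quad\eta:O_-\to O_+,\quad\gamma_1:O_+\to p_1.$$
4. *If $\alpha_\pm\in\mathbb R$ is the change of $\theta$ over one period of $O_\pm$, then $\alpha_+$ is irrational.*

*Proof.* Start with the function $\tau$ and the field $-\partial_\tau$. In small invariant flow boxes centred on $X_\pm$, insert cancelling pairs with local models $\tau^3-\varepsilon\tau\mp(x^2+|w|^2)$.

The quotient of a section $\{\tau=\mathrm{const}\}$ is an annulus. In it, $W^u(p_3)$ and $W^s(p_1)$ give arcs meeting the interior. Insert a diffeomorphism of this annulus that is isotopic to the identity and is a product near the boundary. On each boundary circle, choose it Morse–Smale, with the foot of the flow box in a wandering interval. In the interior, prescribe it on finitely many discs, as in §3.1, to obtain (3).

One unstable separatrix of $p_1$ now goes to $p_0$, and the other tends to a periodic orbit that is attracting within $X_-$. One stable separatrix of $p_3$ comes from $p_4$, and the other comes from a periodic orbit that is repelling within $X_+$. These properties and (3) are open among invariant flows. Approximating the function and the metric by analytic ones, and then averaging, preserves them.

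The only transversality still needed is between $W^u(p_3)$ and $W^s(p_1)$. These meet only where the action is free. Take a Banach space of invariant analytic symmetric tensors that is dense among the smooth invariant ones. Along any connection, smooth invariant perturbations can move $W^u(p_3)$ normally to $W^s(p_1)$ to first order. By density, so can perturbations in this Banach space. Compactness and Sard's theorem show that transversality of any two compact pieces is open and dense. Baire's theorem gives (2).

Finally, add $c\,df(v)\,\partial_\theta$ to $v$. This preserves the quotient flow, the invariant manifolds, and the 1-jets at the zeros. It changes $\alpha_+$ by $c\int_{O_+}df$, so a suitable $c$ gives (4). ∎

By a *polynomial on $Y$* we mean a polynomial in $e^{\pm2\pi i\tau}$, $e^{\pm2\pi ix}$ and $h$. Put
$$a=\tfrac12(h^3-3h)+(1-h^2)^2b,$$
where $b$ is a real polynomial on $Y$. Then $a=\mp1+O(|w|^4)$ near $X_\pm$.

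By the choice of $b$, the periods $A_\pm=\int_{O_\pm}a\,dt$ can be prescribed arbitrarily. Choose $A_-<0<A_+$ so that
$$A_+,\qquad A_-,\qquad A_+\alpha_--A_-\alpha_+$$
are rationally independent. Since $\alpha_+$ is irrational, this excludes only countably many ratios $A_+/A_-$.

No nontrivial character of $\mathbb R\times\mathbb R/\mathbb Z$ then kills both $(A_+,\alpha_+)$ and $(A_-,\alpha_-)$. Apply Kronecker's theorem in the torus obtained by dividing by $(A_-,\alpha_-)$. Since $A_\pm$ have opposite signs, it follows that, for every $k_0$,

$$\{k(A_+,\alpha_+)+l(A_-,\alpha_-):k,l\ge k_0\}\ \text{ is dense in }\ \mathbb R\times\mathbb R/\mathbb Z. \tag{2}$$

### 4.2 A linear extension

Let $\mathcal P_j$ be the space of products of $w^j$ with complex polynomials on $Y$. Let $\mathcal B$ be the Banach space of series
$$\varphi=\sum_{k,l\in\mathbb Z,\ d\ge0,\ j\ge2}c_{kldj}\,e^{2\pi i(k\tau+lx)}h^dw^j,\qquad\|\varphi\|=\sum|c_{kldj}|\,2^{|k|+|l|+d+j}<\infty.$$
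Its elements are analytic and vanish to second order on $X_\pm$. The space $\mathcal P=\bigoplus_{j\ge2}\mathcal P_j$ is dense in $\mathcal B$.

On $M=X\times(\mathbb C\cup\{\infty\})$, let $V_\varphi$ be the analytic field that projects to $v$ and has fibre equation
$$\dot z=az+\varphi.$$
Let $H=(|z|^2-1)/(|z|^2+1)$. Its gradient $Z$ for the round metric is the field $\dot z=z$. Put $F=f-aH/K$ and $e=-df(v)$.

For $\|\varphi\|<1$, both $|da(v)|$ and $|\varphi|^2$ are at most $Ce$. The term of $dF(V_\varphi)$ containing $\varphi$ has size at most $2|a||Z||\varphi|/K$. So, for a fixed large $K$,
$$dF(V_\varphi)\le-\frac e2-\frac{a^2|Z|^2}{2K}.$$
It follows that the critical points of $F$ are exactly $(p_i,0)$ and $(p_i,\infty)$. They are nondegenerate. At each one, $V_\varphi$ has the 1-jet of the negative gradient of $F$ for a product metric. The next lemma, applied to $-V_\varphi$, supplies an analytic metric.

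**Lemma 6.** *Let $\alpha$ be an analytic Morse form and $U$ an analytic field on a closed analytic manifold. Suppose that $E=\alpha(U)$ is positive off the zeros of $\alpha$, and that $U$ has the 1-jet of a gradient of $\alpha$ at each zero. Then $U$ is the gradient of $\alpha$ for an analytic metric.*

*Proof.* We seek a positive definite symmetric tensor $G$ with $G\alpha=U$.

Near a zero, the components $u_i$ of $\alpha$ generate the maximal ideal, and $U=G_0u+O(|u|^2)$ with $G_0$ positive definite. Write $e_i\odot e_j=e_ie_j^T+e_je_i^T$. The identity
$$(u_k\,e_i\odot e_j+u_j\,e_i\odot e_k-u_i\,e_j\odot e_k)\,u=2u_ju_ke_i$$
absorbs the remainder. This gives a local analytic solution, equal to $G_0$ at the zero.

Coherent sheaves on a real-analytic manifold have no higher cohomology, by Cartan's Theorem B [Ca]. Hence there is a global analytic symmetric tensor $G_1$ congruent to these local solutions modulo $E^2$. Adding a large multiple of $E^2$ times an analytic positive definite tensor makes $G_1$ positive definite everywhere. Put $U_1=G_1\alpha$ and
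$$G=G_1-\frac{U_1\otimes U_1}{\alpha(U_1)}+\frac{U\otimes U}{E}.$$
Off the zeros, $G\alpha=U$, and $G$ is positive definite by the Cauchy–Schwarz inequality.

Near a zero, $U_1=U+E^2W$ for an analytic field $W$, so $\alpha(U_1)=E(1+E\alpha(W))$. The last two terms of $G$ therefore combine to an analytic tensor that vanishes at the zero. ∎

### 4.3 Coefficients as winding numbers

For a trajectory $\gamma$ of $v$, put
$$I_\gamma(\varphi)=\int_{-\infty}^{\infty}\exp\Big(-\int_0^ta(\gamma(s))\,ds\Big)\varphi(\gamma(t))\,dt.$$
The exponential weight decays exponentially at both ends for connections from $X_+$ to $X_-$. It does so also for lifts of $\gamma_0$ and $\eta$. We fix such lifts and denote them by the same letters.

**Independence.** *Given finitely many of these trajectories with distinct projections to $Y$, the functionals $I_\gamma$ are linearly independent on each $\mathcal P_j$.*

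Indeed, on $\mathcal P_j$ they are given by nonzero finite measures on $Y$, carried by disjoint trajectories. Polynomials are dense in $C(Y)$, which proves the assertion.

We next check transversality. Solving the fibre equation gives the following descriptions over the corresponding invariant manifolds in $X$.

- If $p_i\in X_+$, then $W^u(p_i,0)$ is the graph of a smooth $\mathbb C$-valued function, and $W^s(p_i,\infty)$ is the section $z=\infty$.
- If $p_i\in X_-$, then $W^s(p_i,0)$ is such a graph, and $W^u(p_i,\infty)$ is the section $z=\infty$.
- Each remaining invariant manifold is the complement of one of these sections.

Intersections involving a complement are transverse because $v$ is transverse. The graphs miss $z=\infty$, and there are no connections from $X_-$ to $X_+$. Only intersections of two graphs remain.

Over a connection $\gamma$ from $X_+$ to $X_-$, the difference of the two graphs at $\gamma(0)$ is $\pm I_\gamma(\varphi)$. So $V_\varphi$ is transverse exactly when 0 is a regular value of $\gamma(0)\mapsto I_\gamma(\varphi)$ on the manifolds of these connections. This function is linear in $\varphi$, and each $I_\gamma:\mathcal B\to\mathbb C$ is onto. By Sard's theorem on compact pieces, $V_\varphi$ is transverse for a residual set of $\varphi$.

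Take $p=(p_3,0)$ and $q=(p_0,0)$. Their indices are 3 and 2. Parametrize trajectories from $p_3$ so that $\gamma(0)$ lies on a fixed small invariant 2-sphere $S\subset W^u(p_3)$. Let $\Omega_\lambda\subset S$ be the open set of points that reach $p_0$ with $f$-action $\lambda$.

Let $\lambda_1$ be the action of the connection $p_1\to p_0$. By Lemma 5(2) and compactness, $\partial\Omega_\lambda$ consists of the connections $p_3\to p_1$ of action $\lambda-\lambda_1$. These form finitely many circles, each an orbit of the rotation. Each circle has $\Omega_\lambda$ on exactly one side, because only one separatrix of $p_1$ reaches $p_0$.

The function $\gamma\mapsto I_\gamma(\varphi)$ is continuous on $\overline\Omega_\lambda$. This follows by dominated convergence, since $a$ is close to 1 near the closure of the connection $p_1\to p_0$.

For transverse $V_\varphi$, this function has no zeros on $\partial\Omega_\lambda$. Its zeros in $\Omega_\lambda$ are the instantons from $p$ to $q$ with $F$-action $\lambda'=\lambda-2/K$. Since the complex fibre coorients $W^s(q)$, their signs are their local degrees, up to one overall sign. Thus

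$$n_{\lambda'}(p,q)=\pm\operatorname{wind}\big(I(\varphi)|_{\partial\Omega_\lambda}\big). \tag{3}$$

### 4.4 Exact vanishing on a circle

**Lemma 7.** *Arbitrarily near any $\varphi\in\mathcal P$ there is $\varphi'\in\mathcal P$ such that $I(\varphi')$ vanishes identically on some circle of connections from $p_3$ to $p_1$.*

*Proof.* We first prove an approximation statement. Given $\rho_1,\dots,\rho_L>0$ and $\beta_1,\dots,\beta_L\in\mathbb R/\mathbb Z$, there is a sequence of connections $\gamma:p_3\to p_1$ along which

$$I_\gamma(\psi)\longrightarrow I_{\gamma_0}(\psi)+\sum_{\ell=1}^L\rho_\ell\, I_{R_{\beta_\ell}\eta}(\psi)\qquad\text{for all }\psi\in\mathcal B. \tag{4}$$

By the inclination lemma, for all large integers $k_\ell,l_\ell$, the quotient flow has a connection with itinerary
$$\gamma_0,\ O_+^{k_1},\ \delta,\ O_-^{l_1},\ \eta,\ O_+^{k_2},\ \dots,\ \delta,\ O_-^{l_L},\ \eta,\ O_+^{k_{L+1}},\ \gamma_1.$$
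The exponents count turns near the periodic orbits. As they tend to infinity, the transition pieces converge to the named trajectories. Lift the connection so that $\gamma(0)\to\gamma_0(0)$. Put $t_0=0$, and let $t_\ell$ be the time at which the $\ell$th passage along $\eta$ crosses a fixed section in $Y$ through $\eta(0)$.

The increment of $(\int a\,dt,\theta)$ over $[t_{\ell-1},t_\ell]$ is
$$c_\ell+k_\ell(A_+,\alpha_+)+l_\ell(A_-,\alpha_-)+o(1),$$
where $c_\ell$ is constant. To see this, note that both coordinates are integrals of smooth functions on the interior of $Y$. On the $j$th of $k$ turns near a hyperbolic orbit, the distance to that orbit is $O(e^{-cj}+e^{-c(k-j)})$. The errors are therefore uniformly summable, and their sums converge.

By (2), we can let the exponents tend to infinity in such a way that the weight at $t_\ell$ tends to $\rho_\ell$ and $\gamma(t_\ell)\to R_{\beta_\ell}\eta(0)$. Because $A_-<0<A_+$, the weight is bounded by $C\sum_{\ell=0}^Le^{-c|t-t_\ell|}$. Dominated convergence around each $t_\ell$ proves (4).

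Now write $\varphi=\sum_{j\in J}\varphi_j$, with $J$ finite and $\varphi_j\in\mathcal P_j$. After a small change, $I_\eta(\varphi_j)\ne0$ for all $j\in J$. Put $d_j=-I_{\gamma_0}(\varphi_j)/I_\eta(\varphi_j)$. Choose
$$L>2\max J,\qquad\beta_\ell=\ell/L,\qquad\rho_\ell=\frac1L\Big(C_0+2\operatorname{Re}\sum_{j\in J}d_je^{-2\pi ij\beta_\ell}\Big),$$
with $C_0$ so large that every $\rho_\ell$ is positive. Then $\sum_\ell\rho_\ell e^{2\pi ij\beta_\ell}=d_j$. Since $I_{R_\beta\gamma}=e^{2\pi ij\beta}I_\gamma$ on $\mathcal P_j$, formula (4) gives $I_\gamma(\varphi_j)\to0$.

By independence, choose $\psi_j\in\mathcal P_j$ with $I_{\gamma_0}(\psi_j)=1$ and $I_\eta(\psi_j)=0$. Then $I_\gamma(\psi_j)\to1$. Hence
$$\varphi'=\sum_{j\in J}\Big(\varphi_j-\frac{I_\gamma(\varphi_j)}{I_\gamma(\psi_j)}\,\psi_j\Big)$$
tends to $\varphi$ along the sequence. The functional $I_\gamma$ kills each summand, so $I_{R_\beta\gamma}(\varphi')=0$ for every $\beta$. ∎

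*Proof of Theorem C.* Take $\varphi'$ and a circle $\mathcal C\subset\partial\Omega_\lambda$ as in Lemma 7. By independence, there is $\psi\in\mathcal P_2$ such that $I(\psi)$ is zero on $\mathcal C$ and nowhere zero on the other boundary circles. Add a generic small complex multiple of $\psi$ to $\varphi'$. Now $I(\varphi')$ vanishes on $\mathcal C$ and has no zeros on the other circles.

For any $N\geq2$, choose $\psi_N\in\mathcal P_N$ with $I(\psi_N)\ne0$ on $\mathcal C$. For all sufficiently small $\varepsilon>0$, the function $I(\varphi'+\varepsilon\psi_N)$ has winding number $\pm N$ on $\mathcal C$. Its winding numbers on the other circles are those of $I(\varphi')$.

So, for each $j$, there is an open dense set of $\varphi$ in the unit ball of $\mathcal B$ for which, for some $\lambda$, the right side of (3) is defined and exceeds $j\Psi(\lambda')$ in absolute value. By Baire's theorem, some transverse $V_\varphi$ satisfies $(*)$. Lemma 6 supplies the analytic metric.

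For $n>6$, take the product with $S^{n-6}$ and add its height function. The product flow is transverse, and the coefficients between critical points over the minimum are unchanged up to sign. ∎

## 5. Dimension three

A zero of index 1 has only two outgoing trajectories, and a zero of index $n-1$ has only two incoming ones. So Theorem D needs proof only for $n=3$ and indices $(2,1)$. We may also assume $[\omega]\ne0$, since otherwise there are finitely many instantons.

For a plane path $\gamma$ and a point $z\notin\gamma$, let $\Theta(\gamma,z)$ be the net change of $\arg(\gamma-z)$. A path with boundedly many smooth pieces and bounded total curvature has $|\Theta|$ bounded uniformly in $z$. Indeed, it splits into boundedly many graphs, each of which misses a ray from $z$.

### 5.1 Passage near a saddle has bounded twist

Consider a zero of index 2; index 1 is treated by reversing time. The linearization is diagonalizable over $\mathbb R$, because $v$ is a gradient. Straighten the invariant manifolds, reparametrize time, and rescale. On the cylinder $|x|\le1$, $|y|\le1$ in $\mathbb R\times\mathbb R^2$, the flow becomes
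$$\dot x=-x,\qquad\dot y=G(x,y),\qquad G(x,0)=0,\qquad\|D_yG-\Lambda\|\le\varepsilon(|x|+|y|).$$
Here $\Lambda$ is diagonal and positive, and $\varepsilon$ is as small as we wish.

Identify the entrance disc $\{x=1\}$ with the unit disc $\mathbb D$. Identify the exit half-annulus $\{|y|=1,\ 0<x\le1\}$ with $\mathbb D\setminus\{0\}$ by $(x,y)\mapsto xy$. The passage map then extends to a homeomorphism $T:\mathbb D\to\mathbb D$ fixing 0. The half $x<0$ is treated in the same way.

**Lemma 8.** *There is $C$ such that $|\Theta(T\gamma,Tz)-\Theta(\gamma,z)|\le C$ for every path $\gamma$ in $\mathbb D$ and every $z\in\mathbb D\setminus\gamma$.*

*Proof.* Follow the orbit of $(1,b)$, using $s=x$ as a parameter. While the orbit is in the cylinder, put $b_s=s\,y(s)$. After it exits, put $b_s=Tb$. This defines an isotopy from the identity, at $s=1$, to $T$, at $s=0$.

By homotopy invariance of the argument, it suffices to bound the net change of $\arg(b_s-z_s)$ for distinct $b,z$. We then apply the bound to the two endpoints of $\gamma$.

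While both orbits are inside, the difference $\delta$ of their $y$-coordinates satisfies $\dot\delta=(\Lambda+E(t))\delta$. Since $|x|$ decreases exponentially and $|y|$ increases exponentially, $\int\|E(t)\|\,dt=O(\varepsilon)$. The argument $\phi$ of $\delta$ therefore satisfies
$$\dot\phi=c\sin2\phi+O(\|E(t)\|).$$
For small $\varepsilon$, it cannot cross a whole quadrant against the sign of $c\sin2\phi$. Its net change is thus less than $2\pi$.

After the first orbit exits, its point stays fixed on a circle about 0, and the other point stays in the closed disc bounded by that circle. The argument changes by at most $\pi$ during this period. ∎

### 5.2 Proof of Theorem D

Use (T3), and pass to the cyclic cover on which $f$ is real-valued. Fix a zero $p$ of index 2. Let $N_0,\dots,N_L$ be regular levels separating the successive critical levels below $p$. Choose them periodically, so that only finitely many surfaces and passage maps occur. All constants below are independent of $L$.

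Define two finite subsets of $N_j$.

- $Y_j$ consists of the points on unstable separatrices of the index-1 zeros between $p$ and $N_j$.
- $Z_j$ consists of the points on stable separatrices of the index-2 zeros between $N_j$ and $N_L$.

They are disjoint by transversality.

The trace of $W^u(p)$ in $N_0$ is a circle. As it descends past an index-2 zero, its closure misses the two stable points, by transversality. At an index-1 zero, it is cut at finitely many transverse intersections with the stable circle $\beta$. The new ends converge to the two unstable points. At an index-0 zero a sphere component of the level is discarded, and at an index-3 zero one is added. The trace therefore defines classes
$$c_j\in H_1(N_j\setminus Z_j,\ Y_j).$$

The class $c_{j+1}$ is the image of $c_j$ under a homomorphism. At an index-2 zero, this homomorphism is induced by the flow. At an index-1 zero, it is obtained by passing to homology relative to $Y_j\cup\beta$ and using excision. On paths, this means cutting along $\beta$ and collapsing its two sides.

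We take all chains and homology groups in the preimages of these sets in the universal cover of $M$, starting from a lift $\tilde p$. Every replacement below occurs within a ball in $M$, so it lifts.

Call a smooth arc *short* if its length plus its total absolute geodesic curvature is at most 1. Let $\ell_{\tilde z}$ be a small loop around a lift $\tilde z$ of $z\in Z_j$. Consider all representations
$$c=\Big[\sum_ia_i\sigma_i+\sum_{\tilde z}u_{\tilde z}\ell_{\tilde z}\Big]$$
with integer coefficients, where the $\sigma_i$ are lifts of short arcs avoiding $Z_j$. Define
$$\|c\|=\inf\Big(\sum_i|a_i|+\max_{z\in Z_j}\sum_{\tilde z\text{ over }z}|u_{\tilde z}|\Big).$$
Taking the maximum over $z$ makes our estimates independent of the number of punctures. We claim that

$$\|c_{j+1}\|\le C\|c_j\|. \tag{5}$$

We use the following replacement rule. Suppose that two paths in a coordinate disc have the same endpoints, avoid the punctures, and have bounded $|\Theta|$ at every puncture. Then they differ in homology by $\sum u_z\ell_z$ with all $u_z$ bounded, since the $u_z$ are winding numbers. Any two points outside the punctures in a convex chart can be joined by a two-segment polygon that avoids the punctures.

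On a compact set away from the stable sphere, the passage map is a fixed diffeomorphism. There it sends a short arc to a sum of boundedly many short arcs. It also sends each loop $\ell_z$ to such a loop, unless $z$ is a stable point of the zero being passed. After a bounded subdivision of the arcs, only the following cases remain.

*Index 2.* Let $\sigma$ be a short arc in an entrance disc. By Lemma 8, $T\sigma$ has bounded $|\Theta|$ at every puncture, including 0. Replace it by two segments that are straight in polar coordinates, each making at most one turn. In $\mathbb D$ these have bounded total curvature, so the replacement rule applies. In the exit annulus, they form boundedly many short arcs.

A loop around 0 becomes a circle $\{x=\mathrm{const}\}$ in the exit annulus, which also consists of boundedly many short arcs. There are only two such punctures in $N_j$. The total coefficient of the loops already present there is at most twice the maximum in the definition of the norm.

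*Index 1.* Let $\sigma$ be a short arc in a coordinate rectangle of the entrance annulus. Replace it by a two-segment polygon, and cut the polygon at $\beta$. Under the collapse $(x,y)\mapsto|x|y$, each piece becomes an arc of bounded total curvature in $\mathbb D$. The passage map then applies $T^{-1}$. By Lemma 8, the image has bounded $|\Theta|$, so we can replace it by a two-segment polygon in the exit disc.

Each short arc has thus produced boundedly many short arcs, together with a bounded coefficient at each puncture. Indices 0 and 3 are immediate. This proves (5). Since $\|c_0\|\le C$, we obtain $\|c_j\|\le C^{j+1}$.

Suppose that an index-1 zero $q$ lies between $N_j$ and $N_{j+1}$. Let $y\in N_{j+1}$ be one of its two unstable points. The coefficients of the lifts of $y$ in $\partial c_{j+1}$ are the numbers $\pm n(\tilde p,\tilde q)$. Hence
$$\sum_{\tilde q\text{ over }q}|n(\tilde p,\tilde q)|\le2\|c_{j+1}\|.$$
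Summing over $j<L$, with $L\le C\lambda+C$ by (T3), proves the theorem. ∎

## 6. Density of exponential growth

We prove Theorem E. We may start with a smooth metric and assume $[\omega]\ne0$. Put $s=r+n+2$.

The plan is to make the passage maps semialgebraic, and then obtain transversality by infinitely many perturbations. These are supported in sets with increasing return times, which keeps the total complexity exponential. For the semialgebraic facts used here, see [BCR].

**Step 1: linear zeros.** Perturb the metric so that the eigenvalues at each zero are rational and have no resonances of order at most $s$. By the Poincaré–Dulac normal form, in suitable coordinates $v$ is linear up to a remainder $O(|x|^{s+1})$. Cut off this remainder in a ball of radius $\delta$. By (1), the new field is the negative gradient for a $C^{s-1}$ metric at $C^{s-1}$-distance $O(\delta)$ from the old one. So we may assume that $v$ is smooth, and that near each zero it is diagonal linear with rational eigenvalues.

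**Step 2: semialgebraic passage maps.** Choose $f$ as in (T3), and list its critical points cyclically as $p_1,\dots,p_\nu$ in the direction of the flow. Let $N_i^+$ and $N_i^-$ be levels just above and below $p_i$. Let $S_i^+\subset N_i^+$ and $S_i^-\subset N_i^-$ be the stable and unstable spheres. The flow is described by diffeomorphisms
$$T_i:N_i^+\setminus S_i^+\to N_i^-\setminus S_i^-,\qquad h_i:N_i^-\to N_{i+1}^+.$$

In linear coordinates at $p_i$, with $x$ stable and $y$ unstable, put
$$\Sigma_i^+=\{|x|=\varepsilon,\ |y|<\varepsilon\},\qquad\Sigma_i^-=\{|y|=\varepsilon,\ |x|<\varepsilon\}.$$
These sets embed by the flow as neighbourhoods of $S_i^\pm$. The passage between them is semialgebraic, because the eigenvalues are rational.

By the Nash–Tognoli theorem, identify $N_i^+$ with a compact nonsingular algebraic set in some $\mathbb R^d$. It has a smooth semialgebraic tubular retraction $\Pi$. Approximate the embedding of $\overline{\Sigma_i^+}$ by $\Pi$ composed with a polynomial map. By isotopy extension, we can adjust the identification so that this embedding is itself semialgebraic.

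Give $N_i^-$ the finite semialgebraic atlas coming from $N_i^+\setminus S_i^+$ and $\Sigma_i^-$. Then $T_i$ is semialgebraic. Using polynomials and a semialgebraic $C^s$ partition of unity, approximate $h_i$ in $C^s$ by $\Pi\circ H_i$, where $H_i:N_i^-\to\mathbb R^d$ is semialgebraic and $C^s$.

**Step 3: transversality.** The *length* of a trajectory segment is the number of maps $h_i$ that it passes through. Let $\chi$ be a piecewise polynomial $C^s$ cutoff, equal to 1 on $[0,\frac12]$ and to 0 on $[1,\infty)$. Put $\rho_i=|x|^2$ on $\Sigma_i^-$.

We choose small numbers $\delta_k\le\delta_{k-1}/2$ and vectors $c_{ik}\in\mathbb R^d$, and set
$$U_{ik}=\{\rho_i<\delta_k\},\qquad h_i^{(k)}=\Pi\Big(H_i+\sum_{j\le k}\chi(\rho_i/\delta_j)\,c_{ij}\Big),$$
with the cutoffs extended by zero. We require two properties, both for $h^{(k)}$ and for all later systems.

- **(a$_k$)** All connections of length at most $k$ are transverse, and the number of instantons of each such length is that of $h^{(k)}$.
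- **(b$_k$)** No segment of length between 1 and $k-1$ runs from $U_{ik}$ to $U_{ik}$.

Suppose that stage $k-1$ is complete. Then (b$_k$) holds on a neighbourhood of $h^{(k-1)}$ if $\delta_k$ is small. Otherwise compactness would give a possibly broken connection from $p_i$ to itself, of length less than $k$. This is impossible, since the index drops along each transverse connection.

By (b$_k$), a segment of length $k$ starting on $S_i^-$ is affected by $c_{ik}$ only at its first step. Its endpoint in $N^+_{i+k}$ therefore depends submersively on $c_{ik}$. Since $s>n$, Sard's theorem makes all connections of length $k$ transverse for almost every small choice of $(c_{ik})_i$. By compactness, as in (T2), property (a$_k$) then holds on a neighbourhood of $h^{(k)}$.

Choose all later vectors so small that the maps converge in $C^s$, and so that the later systems and their limit remain in all these neighbourhoods. The limit is transverse, and it can be taken arbitrarily $C^s$-close to the original maps $h_i$. By (T1), it is realized by a metric arbitrarily $C^r$-close to the original metric.

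**Step 4: counting.** It suffices to bound the number of instantons of length $L$ for $h^{(L)}$. Such an instanton is determined by the points $z_1,\dots,z_L$ at which the maps $h_i^{(L)}$ are applied. For $z_l\in N_i^-$, define its *depth* by
$$d_l=1+\#\{j\le L:z_l\in U_{ij}\}.$$

On a set of fixed depth, all cutoffs except at most one equal 0 or 1. The map there has the form
$$\Pi\big(H_i+c+\chi(\rho_i/\delta)\,c'\big)$$
for constants $c,c',\delta$. These maps and their domains belong to finitely many fixed semialgebraic families.

Fix the initial zero and the sequence of depths. By quantifier elimination in these families, the corresponding finite set of instantons is covered by at most $C^L$ subsets of the following kind. Each is defined, in at most $CL$ variables, by at most $CL$ polynomial equations and strict inequalities of degree at most $C$.

Replace each inequality $P>0$ by an equation $u^2P=1$ in a new variable $u$. A real algebraic set in $\mathbb R^N$ defined by equations of degree at most $D$ has at most $D(2D-1)^{N-1}$ components [M]. So each sequence of depths accounts for at most $C_1^L$ instantons.

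It remains to count the sequences that occur. By (b$_j$), at most $\nu(L/j+1)\le2\nu L/j$ indices $l$ satisfy $d_l>j$. Hence
$$\sum_l\log d_l=\sum_{j=1}^L\#\{l:d_l>j\}\,\log\Big(1+\frac1j\Big)\le2\nu L\sum_{j\geq 1}j^{-2}\le4\nu L.$$
Every sequence that occurs therefore has $\prod_ld_l^{-2}\ge e^{-8\nu L}$. The sum of $\prod_ld_l^{-2}$ over all sequences of $L$ positive integers is less than $2^L$. So at most $(2e^{8\nu})^L$ sequences occur.

The number of instantons of length $L$ is thus at most $C_2^L$. By (T3), length is at most $C\lambda+C$ when the action is at most $\lambda$. This proves Theorem E. ∎

## References

[Ar] V. I. Arnold, *Dynamics of intersections*, in Analysis, et cetera, Academic Press, 1990, 77–84.

[AM] M. Artin and B. Mazur, *On periodic points*, Ann. of Math. 81 (1965), 82–99.

[BCR] J. Bochnak, M. Coste and M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

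[BD] C. Bonatti and L. J. Díaz, *Persistent nonhyperbolic transitive diffeomorphisms*, Ann. of Math. 143 (1996), 357–396.

[BH1] D. Burghelea and S. Haller, *Dynamics, Laplace transform and spectral geometry*, arXiv:math/0508216.

[BH2] D. Burghelea and S. Haller, *Torsion, as a function on the space of representations*, arXiv:math/0507587.

[Ca] H. Cartan, *Variétés analytiques réelles et variétés analytiques complexes*, Bull. Soc. Math. France 85 (1957), 77–99.

[GST] S. V. Gonchenko, L. P. Shilnikov and D. V. Turaev, *On models with non-rough Poincaré homoclinic curves*, Physica D 62 (1993), 1–14.

[H] M. Hutchings, *Reidemeister torsion in generalized Morse theory*, arXiv:math/9907066.

[Ka] V. Kaloshin, *Generic diffeomorphisms with superexponential growth of number of periodic orbits*, arXiv:math/9902159.

[Ko] O. S. Kozlovskii, *The dynamics of intersections of analytic manifolds*, Dokl. Math. 45 (1992), 425–427.

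[LM] F. Laudenbach and C. Moraga Ferrándiz, *Homoclinic bifurcation in Morse–Novikov theory, a doubling phenomenon*, Ann. Inst. Fourier, doi:10.5802/aif.3727.

[M] J. Milnor, *On the Betti numbers of real varieties*, Proc. Amer. Math. Soc. 15 (1964), 275–280.

[N] S. P. Novikov, *Quasiperiodic structures in topology*, in Topological Methods in Modern Mathematics, Publish or Perish, 1993.

[P1] A. Pajitnov, *The incidence coefficients in the Novikov complex are generically rational functions*, arXiv:dg-ga/9603006.

[P2] A. Pajitnov, *Incidence coefficients in the Novikov complex for Morse forms: rationality and exponential growth properties*, arXiv:dg-ga/9604004.

[P3] A. Pajitnov, *$C^0$-generic properties of boundary operators in Novikov complex*, arXiv:math/9812157.

[P4] A. Pajitnov, *On the conical Novikov homology*, arXiv:1912.09725.

[PM] J. Palis and W. de Melo, *Geometric Theory of Dynamical Systems*, Springer, 1982.

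[S] D. Schütz, *Gradient flows of closed 1-forms and their closed orbits*, arXiv:math/0009055.

[St] S. Sternberg, *On the structure of local homeomorphisms of Euclidean $n$-space, II*, Amer. J. Math. 80 (1958), 623–631.
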